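\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\fg{\mathfrak g}
\newcommand\fB{\mathfrak B}
\newcommand\M{\mathbf M}
\newcommand\bP{\mathbf P}
\newcommand\bE{\mathbf E}
\newcommand\bC{\mathbf C}

\title{Triviality at rate $1/\log L$ for Ising and $\varphi^4$ models\\ of effective dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the renormalised coupling at scale $L$ of an Ising or $\varphi^4$ model is $O(1/\log L)$, uniformly in $\beta\le\beta_c$. This holds for every reflection positive interaction on $\Z^4$, and for every interaction comparable to $|x|^{-3d/2}$ in dimensions $d\le3$. It is the order predicted by the renormalisation group. Earlier work gave $(\log L)^{-c}$ under additional assumptions, and no rate when $d=2,3$. For interactions comparable to $|x|^{-d-\alpha}$ with $\alpha\le d/2$ and $\alpha<2$, we also compute the asymptotics of the two-point function, without reflection positivity or a small parameter. For regular such interactions this identifies the critical scaling limit as a fractional Gaussian field. The main tool is a new correlation inequality, which bounds intersection probabilities of random currents by a capacity.
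\end{abstract}

\section{Introduction}

\subsection{Motivation}

Whether a ferromagnetic Ising or $\varphi^4$ model has Gaussian scaling limits is decided by Ursell's four-point function $U_4$. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} bounded $U_4$ by a tree diagram. With the infrared bound \cite{FSS}, this gives triviality for $d>4$. For the nearest-neighbour model in $d=4$, Aizenman and Duminil-Copin \cite{ADC} improved the tree diagram bound by a small power of the bubble diagram. They deduced that deviations from Wick's law at scale $L$ are $O((\log L)^{-c})$ for some $c>0$.

Long-range interactions $|x|^{-d-\alpha}$ with $\alpha=d/2$ are marginal in the same way when $d\le3$, see \cite{AF}. Panis \cite{Pan} extended the multi-scale analysis of \cite{ADC} to reflection positive models of effective dimension four. In $d=4$ he obtained the rate $(\log L)^{-c}$ when $J(x)=O(|x|^{-6-\varepsilon})$, and triviality when $J$ has an infinite second moment. For $\alpha=d/2$ he obtained triviality, with no rate when $d=2,3$. Without reflection positivity, mean-field behaviour has been proved when a small parameter is available, by the lace expansion \cite{Sak,HHS,CS} or by the method of \cite{DMPS}.

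The renormalisation group predicts the rate $1/\log L$, and Hara and Tasaki \cite{HT} confirmed this behaviour of the renormalised coupling for the weakly coupled $\varphi^4_4$ model. This paper has three aims. The first is to prove the upper bound $C/\log L$ at arbitrary coupling. The second is to remove assumptions on the interaction. The third is to identify the limit in the long-range case.

We do not use a mixing property of currents. The function $U_4$ measures how much the two-point function drops when a current cluster is deleted. A new correlation inequality bounds this drop by the capacity of the cluster. We then show that the capacity is smaller than the volume by a factor of the order of the bubble diagram. This last step is modelled on Lawler's use of the concentration of the potential along a four-dimensional random walk \cite{Law}.

\subsection{Definitions and statement of the results}

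An \emph{interaction} is an even summable function $J:\Z^d\to[0,\infty)$ with $J(0)=0$ whose support generates $\Z^d$. On a finite $\Lambda\subset\Z^d$, consider the measure proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J(x-y)\tau_x\tau_y\Big)\prod_{x\in\Lambda}\mathrm d\rho_0(\tau_x).
\]
Here $\rho_0$ is either uniform on $\{\pm1\}$ or proportional to $e^{-\tau^4/12-a_0\tau^2}\mathrm d\tau$ with $a_0\in\R$. Any $\varphi^4$ model takes this form after rescaling the field. \emph{The results below hold for both models.} Let $\langle\cdot\rangle_\beta$ be the limit as $\Lambda\nearrow\Z^d$. With $\Lambda_L=[-L,L]^d\cap\Z^d$, set
\[
G(x-y)=G(x,y)=\langle\tau_x\tau_y\rangle_\beta,\qquad \chi_L=\sum_{x\in\Lambda_L}G(x),\qquad \Sigma_L=\sum_{x,y\in\Lambda_L}G(x,y).
\]
Let $\chi=\lim_L\chi_L$ and $\beta_c=\sup\{\beta:\chi<\infty\}$. This is the usual critical point \cite{ABF}, and we only consider cases where it is finite. Ursell's function is
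\[
U_4(x,y,z,t)=\langle\tau_x\tau_y\tau_z\tau_t\rangle_\beta-G(x,y)G(z,t)-G(x,z)G(y,t)-G(x,t)G(y,z),
\]
and it is nonpositive \cite{Leb}. We extend $G$ and $U_4$ multilinearly to functions. With $e_L(x)=e^{-|x|_1/L}$, the \emph{renormalised coupling at scale $L$} is
\[
\fg_L(\beta)=\Sigma_L^{-2}\,|U_4(e_L,e_L,e_L,e_L)|.
\]
For $f$ continuous and compactly supported, let $T_{f,L}=\Sigma_L^{-1/2}\sum_xf(x/L)\tau_x$. Summing Aizenman's bound on the deviation from Wick's law \cite[Proposition 12.1]{Aiz}, as in \cite[Section 5]{Pan}, gives for $z\in\R$
\begin{equation}\label{wick}
\Big|\langle e^{zT_{f,L}}\rangle_\beta-e^{z^2\langle T_{f,L}^2\rangle_\beta/2}\Big|\le C\,z^4\,\big(\sup_x|f(x)|e^{|x|_1}\big)^4\,e^{z^2\langle T_{|f|,L}^2\rangle_\beta/2}\;\fg_L(\beta).
\end{equation}
Thus every subsequential scaling limit is Gaussian when $\fg_L\to0$, and $\fg_L$ gives the rate.

\begin{Thm}\label{thm:rate}
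Assume one of the following:
\begin{enumerate}
\item[$(i)$] $d=4$ and $J$ is reflection positive in the sense of \cite[Section 3.1]{Pan};
\item[$(ii)$] $d\le3$ and $J(x)\asymp|x|^{-3d/2}$.
\end{enumerate}
Then there is $C$ such that $\fg_L(\beta)\le C/\log L$ for all $\beta\le\beta_c$ and $L\ge2$.
\end{Thm}

This rests on a tree diagram bound whose only hypothesis is that the effective dimension is at least four. Call $f:\Z^d\to(0,\infty)$ \emph{$L$-slow} if it is summable and $f(x)\le e^{|x-y|_1/L}f(y)$ for all $x,y$. Put
\[
B_L=\sum_{x\in\Lambda_L}G(x)^2,\qquad \fB_L=\sum_{k\ge0:\,2^k\le L}2^{-kd}\chi_{2^k}^2,\qquad \delta_L=\sup_{r\ge L}r^{-d/2}\chi_r .
\]
The quantity $\fB_L$ is a coarse-grained bubble diagram. It is comparable to $B_L$ for reflection positive models.

\begin{Thm}[Improved tree diagram bound]\label{thm:tree}
Let $d\ge1$ and $\beta\le\beta_c$. Assume that $G(x)\le A(1+|x|)^{-d/2}$ for all $x$. There is $C=C(A,d)$ such that, for all $L\geq1$ and all $L$-slow $f,g$,
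\begin{equation}\label{tree}
|U_4(f,f,g,g)|\le\frac C{\fB_L}\sum_{u\in\Z^d}(G*f)(u)^2\,(G*g)(u)^2 .
\end{equation}
Moreover $\fg_L\le C\delta_L/\fB_L$, which tends to $0$ as $L\to\infty$.
\end{Thm}

\begin{Thm}[Long-range models]\label{thm:LR}
Let $d\ge1$ and $J(x)\asymp|x|^{-d-\alpha}$, where $0<\alpha\le d/2$ and $\alpha<2$.
\begin{enumerate}
\item[$(i)$] Uniformly in $\beta\le\beta_c$, one has $G(x)\lesssim(1+|x|)^{\alpha-d}$ and $\chi_L\asymp\min(L^\alpha,\chi)$.
\item[$(ii)$] As $\beta\nearrow\beta_c$ and $p\to0$ jointly,
\[
\widehat G(p)=\frac{1+o(1)}{\chi^{-1}+\beta(\widehat J(0)-\widehat J(p))}.
\]
\item[$(iii)$] Suppose that $J(x)\sim J_\infty(x)$ as $|x|\to\infty$, with $J_\infty$ continuous on $\R^d\setminus\{0\}$ and homogeneous of degree $-d-\alpha$. At $\beta_c$, the variables $L^{-(d+\alpha)/2}\sum_xf(x/L)\tau_x$ converge jointly in law to the centred Gaussian field with variance
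\[
\int_{\R^d}\frac{|\widehat f(k)|^2}{\beta_c\,\omega(k)}\frac{\mathrm dk}{(2\pi)^d},\qquad\text{where}\quad\omega(k)=\int_{\R^d}(1-\cos k\cdot x)J_\infty(x)\,\mathrm dx .
\]
\end{enumerate}
\end{Thm}

In these results, reflection positivity is replaced by the following estimate.

\begin{Thm}[An infrared bound for arbitrary interactions]\label{thm:IR}
For every interaction $J$, every $0<\beta<\beta_c$ and every $p\in[-\pi,\pi]^d\setminus\{0\}$,
\begin{equation}\label{IR}
\widehat G(p)\le\pi^3\Big(\beta\sum_xJ(x)\operatorname{dist}(p\cdot x,2\pi\Z)^3\Big)^{-1}.
\end{equation}
For every interaction, $\fg_L(\beta_c)\to0$ if $d\ge6$, and $\sum_xG_{\beta_c}(x)^2<\infty$ if $d\ge7$.
\end{Thm}

All of the above derives from one inequality. Write $\sigma(f)=\sum_xf(x)\sigma_x$.

\begin{Thm}\label{thm:char}
Consider a ferromagnetic Ising model on a finite set $V$, and let $\langle\cdot\rangle_h$ be its state in the external field $h\in\R^V$. If $|h'_x|\le h_x$ for all $x$, then for every $f\in\R^V$,
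\[
\big|\langle e^{i\sigma(f)}\rangle_{h'}\big|\le\big|\langle e^{i\sigma(f)}\rangle_h\big| .
\]
In particular $\operatorname{Var}_h\sigma(f)\le\operatorname{Var}_{h'}\sigma(f)$.
\end{Thm}

For $f\ge0$ the variance bound follows from Lebowitz' inequality \cite{Leb}. What is new is that $f$ may change sign. The inequalities of \cite{DSS,ABBD,CJN} are related, but they compare correlation functions entry by entry. Our proof writes a finite field at one site as a mixture of a zero and an infinite field. This idea is inspired by Ding, Song and Sun \cite{DSS}.

\begin{Rem}
We do not prove a matching lower bound on $\fg_L$. The bound \eqref{tree} is smeared, whereas those of \cite{ADC,Pan} are pointwise; the smeared form is the one needed in \eqref{wick}. For finite-range $J$, \eqref{IR} gives $|p|^{-3}$ rather than $|p|^{-2}$. We therefore do not settle general short-range interactions without reflection positivity in $d=4,5$.
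\end{Rem}

\paragraph{Organisation of the paper.} Section \ref{sec:ineq} proves Theorem \ref{thm:char}, the capacity bound and \eqref{IR}. Section \ref{sec:rc} applies them to random currents. Section \ref{sec:tree} proves \eqref{tree}. Section \ref{sec:triv} completes Theorems \ref{thm:tree} and \ref{thm:IR} and treats $d=4$. Section \ref{sec:LR} treats long-range models.

\paragraph{Notations.} We write $|x|$ for the supremum norm, $|x|_+=1+|x|$, $(f,g)=\sum_xf(x)g(x)$ and $\widehat f(p)=\sum_xf(x)e^{ip\cdot x}$. The symbols $\lesssim$ and $\asymp$ hide constants that depend only on the fixed data of the statement being proved. We work at $\beta<\beta_c$, so that $G$ is summable. The estimates are uniform and pass to $\beta_c$, because correlation functions are left-continuous in $\beta$ by Griffiths' inequalities.

\section{A correlation inequality and its consequences}\label{sec:ineq}

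In this section $V$ is finite and $\beta$ is absorbed in the couplings $J_{xy}\ge0$. The zero-field two-point function $G$ is a positive definite matrix. For $S\subset V$, let $G_{V\setminus S}$ be the two-point function after deleting $S$, extended by zero.

We pass from Ising to $\varphi^4$ by the Griffiths--Simon approximation \cite{SG}. Replace each site $x$ by a block of $N$ Ising spins with mutual couplings $N^{-1}(1-2a_0N^{-1/2})$, and set $\tau_x=N^{-3/4}\sum_i\sigma_{x,i}$. In finite volume, the correlations of $\tau$ converge to those of the $\varphi^4$ model as $N\to\infty$.

\subsection{Proof of Theorem \ref{thm:char}}

Let $Z(h)$ be the partition function, defined for complex $h$. We must show that
\begin{equation}\label{char}
|Z(h'+if)|/Z(h')\le|Z(h+if)|/Z(h).
\end{equation}
We use induction on $|V|$, and for fixed $V$ on the number of sites where $h\ne0$. If $h=0$ there is nothing to prove. Otherwise fix $v$ with $h_v>0$, and write
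\[
Z(h+if)=e^{h_v+if_v}A_++e^{-h_v-if_v}A_-,\qquad Z(h)=e^{h_v}a_++e^{-h_v}a_- .
\]
Define $A'_\pm,a'_\pm$ in the same way from $h'$. The numbers $a_\pm$ are the partition functions on $V\setminus\{v\}$ in the fields $h\pm J_{v\cdot}$, and $A_\pm$ are obtained by adding $if$ to these fields.

The vector $(e^{h_v'},e^{-h_v'})$ is a nonnegative combination of $(e^{h_v},e^{-h_v})$ and $(e^{-h_v},e^{h_v})$. By the triangle inequality, it suffices to treat $h'_v=\pm h_v$. The left side of \eqref{char} is unchanged under $h'\mapsto-h'$, so we take $h'_v=h_v$. Since $A_+$ is a nonzero trigonometric polynomial in $f$, we may assume by continuity that $A_+\ne0$. Set
\[
Q(w)=\frac{A'_++wA'_-}{A_++wA_-},\qquad q(r)=\frac{a'_++ra'_-}{a_++ra_-},\qquad b=\frac{A_-}{A_+},\qquad b_0=\frac{a_-}{a_+}.
\]
Our goal is $|Q(w)|\le q(r)$ for $|w|=r=e^{-2h_v}<1$.

The induction hypothesis on $V\setminus\{v\}$, for the fields $h-J_{v\cdot}$ and $h+J_{v\cdot}$, gives $|b|\le b_0$. For the fields $h'+J_{v\cdot}$ and $h+J_{v\cdot}$, it gives $|Q(0)|\le q(0)$. Griffiths' inequality gives $b_0\le1$, so $Q$ has no pole in the open unit disc. The induction hypothesis with $h_v=h'_v=0$ gives $|Q|\le q(1)$ on the unit circle. A pole on the circle is therefore removable, and $|Q|\le q(1)$ on the closed disc.

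There are constants $c,c_0$ with $Q(w)=Q(0)+c/(w^{-1}+b)$ and $q(r)=q(0)+c_0/(r^{-1}+b_0)$. Let $s=(1+b_0)/(r^{-1}+b_0)\in(0,1)$, so that $q(r)=(1-s)q(0)+sq(1)$. Define $w'$ by $1/w'+b=s(1/w+b)$. Then
\[
Q(w)=(1-s)Q(0)+sQ(w'),\qquad |1/w'|\ge s/r-(1-s)b_0=1 .
\]
Hence $|Q(w)|\le(1-s)q(0)+sq(1)=q(r)$, which proves \eqref{char}. The variance bound follows from $|\langle e^{it\sigma(f)}\rangle|^2=1-t^2\operatorname{Var}\sigma(f)+O(t^4)$. \qed

\subsection{Monotonicity and capacity}

\begin{Coro}\label{cor:mono}
For the Ising model, every $f\in\R^V$ and all $u,z,t\in V$:
\begin{enumerate}
\item[$(i)$] $G_{V\setminus\{u\}}(f,f)\ge\min_{c\in\R}G(f-c\delta_u,f-c\delta_u)$;
\item[$(ii)$] $U_4(f,f,\delta_z,\delta_t)\le0$;
\item[$(iii)$] the quadratic form $G^{-1}+J$ is nondecreasing in each coupling $J_{zt}$.
\end{enumerate}
Items $(ii)$ and $(iii)$ also hold for the $\varphi^4$ model.
\end{Coro}

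\begin{proof}
The minimum in $(i)$ is $G(f,f)-(Gf)(u)^2$, the variance of $\sigma(f)$ given $\sigma_u=1$. This conditioning produces the field $J_{u\cdot}\ge0$ on $V\setminus\{u\}$. Apply Theorem \ref{thm:char} with $h'=0$.

For $(ii)$, the case $z=t$ gives $-2(Gf)(z)^2$. If $z\ne t$, let $m_\pm$ and $v_\pm$ be the mean and variance of $\sigma(f)$ given $\sigma_z=1$ and $\sigma_t=\pm1$. With $p_\pm=(1\pm G(z,t))/2$, spin-flip symmetry gives
\[
U_4(f,f,\delta_z,\delta_t)=2p_+p_-(v_+-v_-)-2G(z,t)(p_+m_+^2+p_-m_-^2).
\]
The two conditionings produce the fields $J_{z\cdot}\pm J_{t\cdot}$, so $v_+\le v_-$. By multilinearity, $(ii)$ passes to the $\varphi^4$ limit.

In both models,
\begin{equation}\label{deriv}
\partial G(x,y)/\partial J_{zt}=G(x,z)G(t,y)+G(x,t)G(z,y)+U_4(x,y,z,t).
\end{equation}
So the derivative of $G^{-1}+J$ is $-G^{-1}U_4(\cdot,\cdot,z,t)G^{-1}$, which is positive semidefinite by $(ii)$.
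\end{proof}

\begin{Prop}[Capacity bound]\label{prop:cap}
For the Ising model, $S\subset V$ and $f\in\R^V$,
\[
G(f,f)-G_{V\setminus S}(f,f)\le\max_{\nu\in\R^S}\big[2G(f,\nu)-G(\nu,\nu)\big].
\]
If $f\ge0$, the maximum may be restricted to $\nu\ge0$.
\end{Prop}

\begin{proof}
The claim is that $G_{V\setminus S}(f,f)\ge\Xi:=\min_\nu G(f-\nu,f-\nu)$. The unrestricted version follows by iterating Corollary \ref{cor:mono}$(i)$. For the restricted version we use induction on $|S|$. Let $\nu^*\ge0$ be a minimiser.

If $\nu^*=0$, optimality gives $Gf\le0$ on $S$. Then no path of positive couplings joins the support of $f$ to $S$, and $G_{V\setminus S}(f,f)=G(f,f)=\Xi$.

Otherwise pick $u$ with $\nu^*(u)>0$. By convexity, the minimum is unchanged if we drop the constraint $\nu(u)\ge0$. The induction hypothesis on $V\setminus\{u\}$ provides $\nu\ge0$, supported on $S\setminus\{u\}$, such that
\[
G_{V\setminus S}(f,f)\ge G_{V\setminus\{u\}}(f-\nu,f-\nu)\ge\min_{c\in\R}G(f-\nu-c\delta_u,f-\nu-c\delta_u)\ge\Xi .\qedhere
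\]
\end{proof}

\subsection{The infrared bound}

\begin{proof}[Proof of \eqref{IR}]
On a finite graph, let $g=Gf$. Let $J'$ be obtained from $J$ by removing the edges with $g_xg_y<0$, and let $G'$ be its two-point function. By Corollary \ref{cor:mono}$(iii)$,
\[
G(f,f)=G^{-1}(g,g)\ge G'^{-1}(g,g)-(J-J')(g,g)\ge\sum_{x,y}J_{xy}(g_xg_y)_- .
\]
Apply this on $\Lambda_n$ with $f(x)=\cos(p\cdot x+\theta)$. Since $\chi<\infty$, the function $g$ is bounded, and $g-\widehat G(p)f$ tends to $0$ uniformly as the distance to the boundary grows. If $a=\operatorname{dist}(t,2\pi\Z)$, the average over $\theta$ of $(\cos\theta\cos(\theta+t))_-$ is $(\sin a-a\cos a)/2\pi\ge a^3/2\pi^3$. Average over $\theta$, divide by $|\Lambda_n|$ and let $n\to\infty$. We get
\[
\tfrac12\widehat G(p)\ge\frac{\beta\,\widehat G(p)^2}{2\pi^3}\sum_xJ(x)\operatorname{dist}(p\cdot x,2\pi\Z)^3.\qedhere
\]
\end{proof}

Each basis vector of $\Z^d$ is a sum of points of the support of $J$, so the sum in \eqref{IR} is $\gtrsim|p|^3$. If $J\asymp|x|^{-d-\alpha}$ with $\alpha<2$, summing over $|x|\le1/|p|$ shows that it is $\gtrsim|p|^\alpha$. Thus, for $\beta_c/2\le\beta<\beta_c$,
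\begin{equation}\label{IR2}
\widehat G(p)\lesssim|p|^{-3}\ \text{ in general},\qquad\widehat G(p)\lesssim|p|^{-\alpha}\ \text{ in the long-range case}.
\end{equation}

\section{Random current representation}\label{sec:rc}

\subsection{Classical identities}

For an Ising model on a finite set $V$, let $\bP^{A,B}$ be the law of two independent random currents with sources $A$ and $B$. Let $\bC(x)$ be the cluster of $x$ in their sum, and $\bC(S)=\bigcup_{x\in S}\bC(x)$. We use the following facts, see \cite{Aiz}, \cite[Appendix A]{ADC} and \cite[Section 4]{Pan}:
\begin{align}
U_4(x,y,z,t)&=-2G(x,y)\,\bE^{xy,\emptyset}\big[G(z,t)-G_{V\setminus\bC(x)}(z,t)\big],\label{U4}\\
G(x,y)\bP^{xy,\emptyset}[u\in\bC(x)]&=G(x,u)G(u,y),\label{one}\\
G(x,y)\bP^{xy,\emptyset}[u,v\in\bC(x)]&\le G(x,u)G(u,v)G(v,y)+G(x,v)G(v,u)G(u,y).\label{two}
\end{align}
Identity \eqref{U4} is Aizenman's formula $U_4=-2G(x,y)G(z,t)\bP^{xy,zt}[z\in\bC(x)]$, conditioned on $\bC(x)$. Conditioning on $\bC(S)$ instead gives, for any event $\mathcal A$ determined by $\bC(x)$,
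\begin{equation}\label{markov}
G(x,y)\bP^{xy,\emptyset}[\mathcal A,\ \bC(x)\cap S=\emptyset]=\bE^{\emptyset,\emptyset}\big[G_{V\setminus\bC(S)}(x,y)\,\bP^{xy,\emptyset}_{V\setminus\bC(S)}[\mathcal A]\big].
\end{equation}

\begin{Lem}\label{lem:optree}
For both models and every finitely supported real $f$,
\[
0\le-U_4(f,f,\delta_z,\delta_t)\le C\sum_u(Gf)(u)^2G(u,z)G(u,t),
\]
where $C$ depends only on an upper bound for $\max_x\sum_yJ_{xy}$.
\end{Lem}

\begin{proof}
Consider first a finite Ising model. In the FK representation, $G(\nu,\nu)$ is the expected sum over clusters $K$ of $(\sum_{x\in K}\nu_x)^2$. A vertex $x$ is isolated with probability at least $e^{-2\sum_yJ_{xy}}$, so $G(\nu,\nu)\ge c\sum_x\nu_x^2$. Proposition \ref{prop:cap} then gives $G(f,f)-G_{V\setminus S}(f,f)\le c^{-1}\sum_{u\in S}(Gf)(u)^2$. Insert this in \eqref{U4}, with $z,t$ as sources, and use \eqref{one}. In the Griffiths--Simon approximation $c$ stays bounded below. The sum over a block contributes a factor $N$, and the four two-point functions contribute $N^{-1/4}$ each. So the bound passes to $\varphi^4$, and then to infinite volume.
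\end{proof}

\subsection{A random field that controls $U_4$}

We return to $\Z^d$. Let $f,g$ be positive and summable, and put $F=G*f$ and $H=G*g$. For $n:\Z^d\to[0,\infty)$, define
\[
\Phi(n)=\sup_\nu\Big[2(H,\nu)-G(\nu,\nu)-\sum_u\nu_u^2/n_u\Big],
\]
where $\nu\ge0$ is finitely supported and vanishes where $n$ does.

\begin{Prop}\label{prop:field}
For both models there is a finite measure $\M$ on such fields $n$ with the following properties.
\begin{enumerate}
\item[$(a)$] $|U_4(f,f,g,g)|\le4\M[\Phi(n)]$.
\item[$(b)$] $\M[n_u]\le F(u)^2$ and $\M[n_un_v]\le2F(u)G(u-v)F(v)$.
\item[$(c)$] Let $w\ge0$ be finitely supported, let $X_u=\sum_vw(v)n_{u+v}$, and put
\[
a=\sum_vw(v)G(v)\frac{F(u+v)}{F(u)},\qquad b=2\sum_{v,v'}w(v)w(v')G(v)G(v-v')\frac{F(u+v')}{F(u)}.
\]
If $a>0$ and $\theta>0$, then with $q=e^{-\theta a/2}+4(b-a^2)/a^2$,
\[
\M[n_ue^{-\theta X_u}]\le qF(u)^2,\qquad\M[n_un_ve^{-\theta X_u}]\le2qF(u)G(u-v)F(v).
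\]
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Finite Ising models.} Let $\M=\sum_{x,y}f(x)f(y)G(x,y)\bP^{xy,\emptyset}$, let $\bC=\bC(x)$ and let $n=\one_\bC$. Item $(b)$ follows from \eqref{one} and \eqref{two}. By \eqref{U4} and Proposition \ref{prop:cap},
\begin{equation}\label{capU}
|U_4(f,f,g,g)|\le2\M\Big[\max_{\nu\ge0\text{ on }\bC}\big(2(H,\nu)-G(\nu,\nu)\big)\Big].
\end{equation}
For such $\nu$ we have $2G(\nu,\nu)\ge G(\nu,\nu)+\sum_u\nu_u^2/n_u$. The maximum is therefore at most $2\Phi(n)$, which is $(a)$.

Let $\bP_u=F(u)^{-1}\sum_xf(x)G(u,x)\bP^{ux,\emptyset}$, a probability measure under which we set $\bC=\bC(u)$. Fix $S\subset V$ and write $F_S=G_{V\setminus\bC(S)}f\le F$. By \eqref{markov}, $\bE^{\emptyset,\emptyset}[F_S(u)]=F(u)\bP_u[\bC\cap S=\emptyset]$. Using \eqref{markov} again, then $(b)$ on $V\setminus\bC(S)$ and Griffiths' inequality,
\begin{align*}
\M[u\in\bC,\ \bC\cap S=\emptyset]&\le\bE^{\emptyset,\emptyset}[F_S(u)^2]\le F(u)^2\,\bP_u[\bC\cap S=\emptyset],\\
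\M[u,v\in\bC,\ \bC\cap S=\emptyset]&\le2G(u,v)F(v)\,\bE^{\emptyset,\emptyset}[F_S(u)]=2F(u)G(u,v)F(v)\,\bP_u[\bC\cap S=\emptyset].
\end{align*}
Now let $S$ contain each site $u+v$ independently with probability $1-e^{-\theta w(v)}$. Averaging over $S$ turns $\one\{\bC\cap S=\emptyset\}$ into $e^{-\theta X_u}$. By \eqref{one} and \eqref{two}, $\bE_u[X_u]=a$ and $\bE_u[X_u^2]\le b$, with $a,b$ written in terms of the finite-volume $G$. Chebyshev's inequality gives $\bE_u[e^{-\theta X_u}]\le q$, which is $(c)$.

\emph{Finite $\varphi^4$ models.} Apply the above to the Griffiths--Simon approximation, with test functions $N^{-3/4}f$ and $N^{-3/4}g$. Let $n_x$ be $N^{-1/2}$ times the number of vertices of $\bC$ in the block of $x$. The Ising two-point function between distinct vertices in the blocks of $x$ and $y$ is $N^{-1/2}(G(x,y)+o(1))$. The functions $F,H$ become $N^{-1/4}(F+o(1))$ and $N^{-1/4}(H+o(1))$. Summing over blocks gives $(b)$ and $(c)$ up to $o(1)$, since terms with coinciding vertices contribute $O(N^{-1/2})$.

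For $\nu\ge0$ on $\bC$, put $\bar\nu_x=N^{-1/4}\sum_i\nu_{x,i}$. The Ising quadratic form of $\nu$ is at least $(G+o(1))(\bar\nu,\bar\nu)$. It is also at least $\sum\nu_{x,i}^2\ge\sum_x\bar\nu_x^2/n_x$. So \eqref{capU} gives $(a)$, with $G$ and $H$ perturbed by $o(1)$.

Take a subsequential weak limit of the law of $n$. The total mass and the second moments of $n$ are bounded. Items $(b)$ and $(c)$ pass to the limit by Fatou's lemma. The substitution $\nu=\sqrt n\,\xi$ shows that $\Phi$ is continuous in $(n,G,H)$ on a finite set, and $\Phi\le\sum_uH(u)^2n_u$. So $(a)$ passes to the limit by uniform integrability.

\emph{Infinite volume.} Take a further weak limit as $\Lambda\nearrow\Z^d$. The same argument applies, because $\Phi(n)\le\Phi(n\one_{\Lambda_R})+\sum_{u\notin\Lambda_R}H(u)^2n_u$. By $(b)$, the integral of the last term tends to $0$ as $R\to\infty$, uniformly in $\Lambda$.
\end{proof}

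\section{The improved tree diagram bound}\label{sec:tree}

Throughout this section $f,g$ are $L$-slow, hence so are $F,H$. Write $\mathcal T=\sum_uF(u)^2H(u)^2$.

\subsection{Preliminaries}

Since $G$ is nonnegative and positive definite, for $r\ge1$,
\begin{equation}\label{doubling}
\sup_{x}\sum_{y\in x+\Lambda_{2r}}G(y)\lesssim\chi_r,\qquad\Sigma_r\asymp r^d\chi_r .
\end{equation}
Indeed, the sum is $\lesssim r^{-d}G(\one_{\Lambda_r},\one_{x+\Lambda_{3r}})$. Cover both boxes by translates of $\Lambda_{r/2}$, apply Cauchy--Schwarz, and use $\Sigma_{r/2}\lesssim r^d\chi_r$.

For any $\psi\ge0$, Cauchy--Schwarz on dyadic shells and Young's inequality give
\begin{equation}\label{hardy}
\sum_{2^k\le R}2^{-kd}\Big(\sum_{x\in\Lambda_{2^k}}\psi(x)\Big)^2\lesssim\sum_{x\in\Lambda_R}\psi(x)^2 .
\end{equation}

Let $W_R(x)=G(x)\prod_i(1-|x_i|/R)_+$. This kernel is positive definite, and $2^{-d}G\one_{\Lambda_{R/2}}\le W_R\le G$. Let $W^1,W^2$ be two such kernels and let $\mu_1,\mu_2\ge0$. For $\nu\ge0$ we have $2W^i(\mu_i,\nu)\le2W^i(\mu_i,\mu_i)+\frac12G(\nu,\nu)$. Optimising what remains site by site yields
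\begin{equation}\label{test}
\Phi(n)\le2\sum_{i=1,2}W^i(\mu_i,\mu_i)+\sum_un_u\big(H-W^1*\mu_1-W^2*\mu_2\big)_+(u)^2 .
\end{equation}
The choice $\mu_1=\mu_2=0$ gives the ordinary tree bound $|U_4(f,f,g,g)|\le4\mathcal T$.

\subsection{Concentration of the potential}

\begin{Lem}\label{lem:conc}
Assume $G(x)\le A|x|_+^{-d/2}$. Let $0\le\ell\le R\le L$, and let $\rho$ be the uniform probability on $\Lambda_\ell$. Put $\psi=(G*\rho)\one_{\Lambda_R}$, $w=\psi*\rho$, $m=(\psi,\psi)$ and $X_u=\sum_vw(v)n_{u+v}$. If $m$ exceeds a constant depending on $A$ and $d$, then for all $t>0$,
\[
\M[n_u;X_u\le t]\lesssim m^{4t/m-1}F(u)^2,\qquad\M[n_un_v;X_u\le t]\lesssim m^{4t/m-1}F(u)G(u-v)F(v).
\]
\end{Lem}

\begin{proof}
We show that $a=m+O(1)$ and $b\le m^2+O(m)$ in Proposition \ref{prop:field}$(c)$. For $\theta=4m^{-1}\log m$ this gives $q\lesssim1/m$, and the lemma follows from Markov's inequality.

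Let $G'=G*\rho$. Both $G'$ and $w$ are $\lesssim(\ell+|x|_+)^{-d/2}$, and $w$ is supported in $\Lambda_{2L}$. On that box, $F(u+v)/F(u)=1+O(|v|/L)$. Since $(w,G)=m$, we get $a=m+O(1)$. For $v\in\Lambda_{2L}$,
\[
\sum_{v'}w(v')G(v-v')\frac{|v'|}L\lesssim L^{-1/4}\sum_{v'\in\Lambda_{2L}}|v'|_+^{1/4-d/2}|v-v'|_+^{-d/2}\lesssim1 .
\]
Hence $b=2\sum_vw(v)G(v)(\psi*G')(v)+O(m)$.

Let $T(s)=\sum_{|y|>s}\psi(y)^2$. In $(\psi*G')(v)=\sum_y\psi(y)G'(v-y)$, the terms with $|y|\le2|v|$ contribute $O(1)$. In the other nonzero terms $|v|<|y-v|\le3R/2$, and we use $\psi(y)G'(v-y)\le\frac12(\psi(y)^2+G'(v-y)^2)$. Thus $(\psi*G')(v)\le T(|v|)+O(1)$. The bound on $G'$ also gives $T(s-\ell)\le T(s)+O(1)$. Therefore
\[
\sum_vw(v)G(v)T(|v|)\le\sum_y\psi(y)G'(y)T(|y|-\ell)\le\sum_y\psi(y)^2T(|y|)+O(m)\le\tfrac12m^2+O(m).\qedhere
\]
\end{proof}

\subsection{Proof of \eqref{tree}}

A single use of Lemma \ref{lem:conc} would lose a factor $\log\fB_L$. To avoid this we use the large scales first, and the small scales where the large ones fail.

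By the ordinary tree bound we may assume that $\fB=\fB_L$ is large. Each term of $\fB$ is $O(1)$, so there is a power of two $\ell\le L$ with $\fB/3\le\fB_\ell\le2\fB/3$. We apply Lemma \ref{lem:conc} twice:
\begin{itemize}
\item with no smoothing and $R=\ell$. This gives $w_1=G\one_{\Lambda_\ell}$, $m_1=B_\ell$ and a potential $X_u$;
\item with $\rho$ uniform on $\Lambda_\ell$ and $R=L$. This gives $w_2$, $m_2$ and a potential $Y_u$.
\end{itemize}
By \eqref{hardy}, $m_1\gtrsim\fB$. For $2^k\ge2\ell$, the sum of $G*\rho$ over $\Lambda_{2^k}$ is at least $\chi_{2^{k-1}}\gtrsim\chi_{2^k}$. So \eqref{hardy} also gives $m_2\gtrsim\fB-\fB_\ell\gtrsim\fB$.

Call $v$ \emph{poor} if $Y_v\le m_2/8$. Let $\rho'$ be the uniform probability on $\Lambda_{3\ell}$. For a large constant $K$, set
\[
W^1=W_{2\ell},\quad\mu_1=K\frac{\log m_1}{m_1}\,Hn\one_{\mathrm{poor}},\qquad W^2=W_{4L},\quad\mu_2=\frac K{m_2}\,\rho'*(Hn).
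\]
We claim that
\begin{equation}\label{cover}
(W^1*\mu_1+W^2*\mu_2)(u)\ge H(u)\qquad\text{whenever }X_u>m_1/\log m_1 .
\end{equation}
Note that $H\asymp H(u)$ on $u+\Lambda_{7L}$. If every site of $u+\Lambda_\ell$ is poor, then $W^1*\mu_1(u)\gtrsim KH(u)$. Otherwise take $v\in u+\Lambda_\ell$ that is not poor. We have $w_2\lesssim W^2*\rho*\rho$, and every translate of $\rho*\rho$ by a vector of $\Lambda_\ell$ is $\lesssim\rho'$. Hence $Y_v\lesssim(W^2*\rho'*n)(u)$, and $W^2*\mu_2(u)\gtrsim KH(u)$. This proves \eqref{cover}.

We now integrate the three terms of \eqref{test}. By \eqref{cover} and Lemma \ref{lem:conc} with $t=m_1/\log m_1$, the last term contributes $\lesssim\mathcal T/m_1$. For the other two we use $\sum_{x,y}(FH)(x)k(x-y)(FH)(y)\le\|k\|_1\mathcal T$. Lemma \ref{lem:conc} for $Y$, with $t=m_2/8$, gives
\[
\M[W^1(\mu_1,\mu_1)]\lesssim\Big(\frac{\log m_1}{m_1}\Big)^2m_2^{-1/2}B_{2\ell}\,\mathcal T\lesssim\frac{(\log m_1)^2}{m_1\sqrt{m_2}}\,\mathcal T\lesssim\frac{\mathcal T}\fB .
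\]
Proposition \ref{prop:field}$(b)$ gives $\M[W^2(\mu_2,\mu_2)]\lesssim m_2^{-2}(W^2*\rho',G*\rho')\,\mathcal T$. The measure $\rho'$ is dominated by a sum of boundedly many translates of $\rho$ by vectors of $\Lambda_{2\ell}$. Therefore
\[
(W^2*\rho',G*\rho')\lesssim\sum_{x\in\Lambda_{9L}}(G*\rho)(x)^2\le m_2+O(1).
\]
Altogether $\M[\Phi]\lesssim\mathcal T/\fB$, and Proposition \ref{prop:field}$(a)$ concludes. \qed

\subsection{A qualitative version in Fourier space}

The bound \eqref{IR} gives no pointwise information, so we need a variant.

\begin{Lem}\label{lem:qual}
Assume that $\widehat G_\beta(p)\lesssim|p|^{-d/2}$ for $\beta_c/2\le\beta<\beta_c$, and that $G_{\beta_c}\notin\ell^2$. For every $\eta>0$ there are $\ell,L_0$ and $\epsilon>0$ with the following property. Consider any translation invariant model with finite susceptibility whose two-point function is within $\epsilon$ of $G_{\beta_c}$ on $\Lambda_{2\ell}$. In this model, $|U_4(f,f,g,g)|\le\eta\mathcal T$ for all $L_0$-slow $f,g$.
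\end{Lem}

\begin{proof}
Here $B_\ell$ refers to $G_{\beta_c}$. Let $\widetilde G$ be $G_{\beta_c}$ times a smooth cutoff at scale $\ell$, with values in $[0,1]$, equal to $1$ on $\Lambda_{2\ell}$ and to $0$ outside $\Lambda_{4\ell}$. The modulus $\gamma$ of its Fourier transform satisfies $\gamma(p)\lesssim(|p|+1/\ell)^{-d/2}$. With normalised Haar measure, $B_\ell\le\int\gamma^2\le B_{4\ell}$ and $\int\gamma^2\lesssim\log\ell$. So $B_\ell$ diverges at most logarithmically, and $B_{4\ell}/B_\ell\to1$ along a subsequence.

Split the integral $\int\gamma(k)\gamma(p-k)\,\mathrm dk$ at $|k|=2|p|$, as in the proof of Lemma \ref{lem:conc}. This bounds it by $\int_{|k|>|p|}\gamma^2+O(1)$. Hence
\[
2\sum_v\widetilde G(v)^2(\widetilde G*\widetilde G)(v)\le2\iint\gamma(p)^2\gamma(k)\gamma(p-k)\,\mathrm dk\,\mathrm dp\le B_{4\ell}^2+O(B_{4\ell}).
\]
Apply Proposition \ref{prop:field}$(c)$ to the given model, with $w=G\one_{\Lambda_\ell}$ and $\theta=D/B_\ell$. For fixed $\ell$, as $\epsilon\to0$ and $L_0\to\infty$, we have $a\to B_\ell$ and $\limsup b\le B_{4\ell}^2+O(B_{4\ell})$, uniformly in $u$.

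Use \eqref{test} with $W^1=W_{2\ell}$, $\mu_1=KDB_\ell^{-1}Hn$ and $\mu_2=0$. For a large constant $K$, we have $W^1*\mu_1(u)\ge H(u)$ whenever $X_u>B_\ell/D$. For $\epsilon$ small and $L_0$ large we obtain
\[
\M[\Phi]\lesssim\Big(\frac{D^2B_{4\ell}}{B_\ell^2}+e^{-D/4}+\frac{B_{4\ell}^2-B_\ell^2}{B_\ell^2}\Big)\mathcal T\qquad(D\ge1).
\]
Choose $D$ large, and then $\ell$ large along the subsequence.
\end{proof}

\section{Bounds on the renormalised coupling}\label{sec:triv}

In this section $F=G*e_L$. By \eqref{doubling}, $\|F\|_\infty\lesssim\chi_L$ and $\Sigma_L^2\asymp L^{2d}\chi_L^2$.

\begin{proof}[End of the proof of Theorem \ref{thm:tree}]
The pointwise hypothesis gives $F(u)\lesssim L^d(L+|u|)^{-d/2}$. For $r\ge L$, \eqref{doubling} gives $\sum_{u\in\Lambda_r}F(u)\lesssim L^d\chi_r\le\delta_LL^dr^{d/2}$. Summing over $r=L,2L,4L,\dots$,
\[
\sum_uF(u)^4\lesssim\sum_r\min(\chi_L,L^dr^{-d/2})^3\,\delta_LL^dr^{d/2}\lesssim\delta_LL^{2d}\chi_L^2 .
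\]
With \eqref{tree}, this yields $\fg_L\lesssim\delta_L/\fB_L$. The sequence $\delta_L$ is bounded. Either $\fB_L\to\infty$, or the terms of $\fB_L$ tend to $0$, in which case $\delta_L\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}$(i)$]
We use three consequences of reflection positivity from \cite[Section 3]{Pan}: the infrared bound, the Messager--Miracle-Sol\'e inequality, and the sliding-scale infrared bound, which originates in \cite{ADC}. They provide $\beta_0<\beta_c$ such that, for $\beta_0\le\beta\le\beta_c$, $x\ne0$ and $1\le\ell\le r$,
\[
G(0)\lesssim1,\qquad G(x)\lesssim|x|^{-2},\qquad G(x)\lesssim|x|^{-4}\chi_{|x|},\qquad\chi_r/r^2\lesssim\chi_\ell/\ell^2 .
\]
So Theorem \ref{thm:tree} applies, $\fB_L\gtrsim L^{-4}\chi_L^2\log L$, and $G(x)\lesssim\chi_LL^{-2}|x|^{-2}$ for $|x|>L$. By Young's inequality,
\[
\|F\|_4\le\chi_L\|e_L\|_4+\|G\one_{\Lambda_L^c}\|_4\|e_L\|_1\lesssim L\chi_L .
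\]
Hence $\fg_L\lesssim L^4\chi_L^4/(\fB_LL^8\chi_L^2)\lesssim1/\log L$. For $\beta\le\beta_0$ the susceptibility is bounded, and the ordinary tree bound gives $\fg_L\lesssim L^{-4}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:IR}]
For $d\ge7$, \eqref{IR2} and Parseval's identity give $G_{\beta_c}\in\ell^2$. For any $d$, if $G_{\beta_c}\in\ell^2$, then $\|F\|_2^2=o(L^{2d})$ at $\beta_c$ by dominated convergence in Fourier space. Thus $\|F\|_4^4\le\|F\|_\infty^2\|F\|_2^2=o(\Sigma_L^2)$, and the ordinary tree bound gives $\fg_L(\beta_c)\to0$.

It remains to treat $d=6$ with $G_{\beta_c}\notin\ell^2$. By Lemma \ref{lem:qual}, it suffices to show that $\|F\|_4^4\lesssim\Sigma_L^2$ for $\beta_c/2\le\beta<\beta_c$. We have $0\le\widehat F(p)\lesssim L^d|p|^{-d/2}$ and $\int\widehat F=F(0)\lesssim\chi_L$. Splitting at height $t$,
\[
\int\widehat F^{4/3}\lesssim t^{1/3}\chi_L+L^{2d}t^{-2/3}.
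\]
Take $t=L^{2d}/\chi_L$ and apply the Hausdorff--Young inequality.
\end{proof}

\section{Long-range models}\label{sec:LR}

Let $J$ be as in Theorem \ref{thm:LR}, let $\beta_c/2\le\beta<\beta_c$, and put $m=1/\chi$. We switch on the edges in order of length, as Hutchcroft does for long-range percolation \cite{Hut}. The comparison between the growth of the susceptibility and that of the spatial moments is similar to arguments in \cite{Hut,DMPS}.

\subsection{The flow of truncated models}

For $r\ge1/2$, let $J_r(x)=\beta J(x)\min(1,(2-|x|/r)_+)$, and let $j_r=r\partial_rJ_r$. Then $J_{1/2}=0$ and $0\le j_r\lesssim r^{-d-\alpha}\one_{\Lambda_{2r}}$. For $r\ge2$,
\[
|j_r|:=\sum_xj_r(x)\asymp r^{-\alpha},\qquad T_r:=\sum_x(\beta J-J_r)(x)=\int_r^\infty|j_s|\frac{\mathrm ds}s\asymp r^{-\alpha}.
\]
Let $G^{(r)}\le G$, $\chi^{(r)}$ and $U_4^{(r)}$ refer to the model with couplings $J_r$. By \eqref{deriv},
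\begin{equation}\label{flow}
r\partial_rG^{(r)}=G^{(r)}*j_r*G^{(r)}-k_r,\qquad k_r(x)=-\tfrac12\sum_{z,t}j_r(z-t)U_4^{(r)}(0,x,z,t).
\end{equation}
The inequalities of Lebowitz and Griffiths give $0\le k_r\le G^{(r)}*j_r*G^{(r)}$. This domination justifies the integrated form of \eqref{flow} in infinite volume. Define $\varepsilon_r\in[0,1]$ by $\widehat k_r(0)=\varepsilon_r|j_r|(\chi^{(r)})^2$. Then $r\partial_r(1/\chi^{(r)})=-(1-\varepsilon_r)|j_r|$.

\begin{Lem}\label{lem:eps}
For every $\eta\in(0,1/2]$ there are $r_0$ and $\beta_0<\beta_c$ such that, for $r\ge r_0$ and $\beta_0\le\beta<\beta_c$,
\[
\varepsilon_r\le\eta,\qquad m+(1-\eta)T_r\le1/\chi^{(r)}\le m+T_r .
\]
\end{Lem}

\begin{proof}
Choose $K$ such that $T_r\ge4r^{-\alpha}/K$ for $r\ge2$. We first prove that $\varepsilon_r\le\eta$ under the additional assumption $\chi^{(r)}\le Kr^\alpha$. By translation invariance and the sign of $U_4$,
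\[
\widehat k_r(0)\lesssim r^{-2d-\alpha}\lim_{R\to\infty}|U_4^{(r)}(e_R,e_R,e_r,e_r)| .
\]
Suppose that $|U^{(r)}_4(f,f,g,g)|\le\eta'\mathcal T$ for all $r$-slow $f,g$. This always holds with $\eta'=4$. Then
\[
\varepsilon_r\lesssim\eta'r^{-2d}\|G^{(r)}*e_r\|_2^2\lesssim\eta'K^2r^{2\alpha-d}.
\]
There are three cases.
\begin{itemize}
\item If $\alpha<d/2$, the right side tends to $0$.
\item If $\alpha=d/2$ and $G_{\beta_c}\in\ell^2$, the middle term tends to $0$, since $G^{(r)}\le G_{\beta_c}$.
\item If $\alpha=d/2$ and $G_{\beta_c}\notin\ell^2$, Lemma \ref{lem:qual} applies by \eqref{IR2}. By monotonicity, $G^{(r)}\to G_{\beta_c}$ pointwise as $r\to\infty$ and $\beta\nearrow\beta_c$. So $\eta'$ can be taken arbitrarily small.
\end{itemize}

We now remove the assumption. For fixed $\beta<\beta_c$ it holds for all large $r$. If it holds on $[r,\infty)$ with $r\ge r_0$, then
\[
1/\chi^{(r)}=m+\int_r^\infty(1-\varepsilon_s)|j_s|\frac{\mathrm ds}s\ge m+(1-\eta)T_r\ge2r^{-\alpha}/K .
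\]
This is a strict improvement, so by continuity the assumption holds down to $r_0$.
\end{proof}

Fix $\eta_0$ small enough that $\kappa=(1+2\eta_0)/(1-\eta_0)$ satisfies $\kappa\alpha<2$. Let $r_0,\beta_0$ correspond to $\eta_0$, and assume $\beta\ge\beta_0$. By monotonicity, $\chi^{(r)}\lesssim r^\alpha$ for all $r\ge1/2$.

\begin{Lem}\label{lem:tail}
There is $c>0$ such that, for all $r\ge1/2$, $0\le\lambda\le c/r$ and $1\le i\le d$,
\[
y_r:=\frac1{\chi^{(r)}}\sum_xG^{(r)}(x)(\cosh\lambda x_i-1)\lesssim\lambda^2r^2 .
\]
\end{Lem}

\begin{proof}
Fix $\lambda$ and let $r\le c/\lambda$ vary. By \eqref{flow}, $G^{(r')}\le\sum_{k\ge0}G^{(r)}*((J_{r'}-J_r)*G^{(r)})^{*k}$ for $r'>r$. So $y_r$ is finite and continuous as long as it stays bounded. The $\cosh$ transform of a convolution of even functions is the product of their transforms. Since $k_r\ge0$, \eqref{flow} gives
\[
r\partial_ry_r\le|j_r|\chi^{(r)}\big[(1+\varepsilon_r+y_r)y_r+C\lambda^2r^2(1+y_r)^2\big].
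\]
We have $y_{1/2}=0$ and $|j_r|\chi^{(r)}\lesssim1$. So $y_r\lesssim\lambda^2$ for $r\le r_0$, if $c$ is small. For $r\ge r_0$, and as long as $y_r\le\eta_0$,
\[
r\partial_ry_r\le\kappa\,(r\partial_r\log\chi^{(r)})\,y_r+C\lambda^2r^2 .
\]
Lemma \ref{lem:eps} gives $\chi^{(r)}/\chi^{(s)}\lesssim(r/s)^\alpha$ for $r\ge s\ge r_0$. By Gr\"onwall's lemma,
\[
y_r\lesssim\lambda^2r^{\kappa\alpha}+\int_{r_0}^r(r/s)^{\kappa\alpha}\lambda^2s^2\frac{\mathrm ds}s\lesssim\lambda^2r^2 .
\]
For $c$ small this is less than $\eta_0$, so the bound holds up to $r=c/\lambda$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:LR} and \ref{thm:rate}$(ii)$}

\begin{proof}[Proof of Theorem \ref{thm:LR}$(i)$]
By \eqref{flow} and Lemma \ref{lem:tail},
\[
r\partial_rG^{(r)}(x)\lesssim r^{-d-\alpha}(\chi^{(r)})^2e^{-c|x|/r}\lesssim r^{\alpha-d}e^{-c|x|/r}.
\]
Integrating against $\mathrm dr/r$ gives $G(x)\lesssim|x|_+^{\alpha-d}$, and hence $\chi_L\lesssim\min(L^\alpha,\chi)$. By Lemma \ref{lem:tail}, half of the mass of $G^{(r)}$ lies in $\Lambda_{Cr}$. So $\chi_{Cr}\ge\chi^{(r)}/2\gtrsim1/(m+r^{-\alpha})$ for $r\ge r_0$. Bounded $L$ and $\beta\le\beta_0$ are covered by monotonicity in $\beta$ and by $G(0)\gtrsim1$.
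\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}$(ii)$]
Here $\alpha=d/2$. By Theorem \ref{thm:LR}$(i)$, Theorem \ref{thm:tree} applies and gives $\fg_L\lesssim\delta_L/\fB_L$, with $\delta_L\lesssim1$ and $\fB_L\gtrsim1$. If $\chi\ge L^{\alpha/2}$, then $\chi_r\gtrsim r^\alpha$ for $r\le\sqrt L$, so $\fB_L\gtrsim\log L$. Otherwise $\delta_L\le\chi L^{-\alpha}\le L^{-\alpha/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}$(ii)$]
Lemma \ref{lem:optree}, read in Fourier space, gives
\[
0\le\widehat k_r(p)\lesssim(j_r,G^{(r)}*G^{(r)})\,\widehat G^{(r)}(p)^2\lesssim r^{\alpha-d}\,\widehat G^{(r)}(p)^2 .
\]
By \eqref{flow}, $\widehat G^{(r)}(p)$ therefore stays positive. Its inverse $u_r(p)$ satisfies $r\partial_ru_r(p)=-\widehat j_r(p)+\Gamma_r$, where $\Gamma_r=\widehat k_r(p)u_r(p)^2$. Using $\alpha\le d/2$ and $\widehat k_r(p)\le\widehat k_r(0)$,
\begin{equation}\label{gamma}
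0\le\Gamma_r\lesssim r^{-\alpha},\qquad\Gamma_r\le\varepsilon_r|j_r|\,\big(u_r(p)/u_r(0)\big)^2 .
\end{equation}

Fix small $\delta,\eta>0$, and put $s=\delta/|p|$ and $s'=1/(\delta|p|)$. For $p$ near $0$ and $\beta$ near $\beta_c$, Lemma \ref{lem:eps} holds with this $\eta$ for all $r\ge s$. Lemma \ref{lem:tail} gives $\sum_x|x|^2G^{(s)}(x)\lesssim s^2\chi^{(s)}$. Hence
\[
u_s(p)=(1+O(\delta^2))\,u_s(0)=m+T_s+O\big(\delta^2m+(\delta^2+\eta)s^{-\alpha}\big).
\]
For $s\le r\le s'$, the first bound in \eqref{gamma} gives $u_r(p)\lesssim m+s^{-\alpha}$, while $u_r(0)\gtrsim\delta^{2\alpha}(m+s^{-\alpha})$. The second bound in \eqref{gamma} then gives $\Gamma_r\lesssim\eta\delta^{-4\alpha}r^{-\alpha}$. Using the first bound for $r\ge s'$,
\[
\int_s^\infty\Gamma_r\frac{\mathrm dr}r\lesssim(\eta\delta^{-5\alpha}+\delta^\alpha)|p|^\alpha .
\]
Also $\sum_xJ_s(x)(1-\cos p\cdot x)\lesssim\delta^{2-\alpha}|p|^\alpha$. Integrating the equation for $u_r(p)$ from $s$ to $\infty$, we obtain
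\[
\frac1{\widehat G(p)}=m+\beta(\widehat J(0)-\widehat J(p))+O\big(\delta^2m+(\delta^{2-\alpha}+\delta^\alpha+\eta\delta^{-5\alpha})|p|^\alpha\big).
\]
Since $\widehat J(0)-\widehat J(p)\asymp|p|^\alpha$, it remains to choose $\delta$ small and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}$(iii)$]
By Riemann sums, $L^\alpha(\widehat J(0)-\widehat J(k/L))\to\omega(k)$. For smooth $f$, write the variance in Fourier space. Let $\beta\nearrow\beta_c$, so that $m\to0$, and then let $L\to\infty$. Item $(ii)$ and the domination \eqref{IR2} give the stated limit. The bound $\Sigma_L\asymp L^{d+\alpha}$ extends it to continuous $f$. By item $(i)$ and Theorem \ref{thm:tree}, $\fg_L(\beta_c)\to0$. So \eqref{wick} gives convergence of the Laplace transforms, and joint convergence follows by linearity in $f$.
\end{proof}

\end{document}
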